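\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{hypothesis}{Hypothesis $\mathrm S(\pi,N)$}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\FF}{\mathfrak F}
\newcommand{\sL}{\mathscr L}
\newcommand{\cN}{\mathcal N}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}

\title[Exceptional zeros and the spacing of zeros]{Exceptional zeros of Rankin--Selberg $L$-functions and the spacing of zeros}
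\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ and $\pi'$ be unitary cuspidal automorphic representations of $\GL(n)$ and $\GL(n')$ over $\Q$. We prove that if $L(1,\pi\times\pi')$ is exceptionally small, then, as $\tau$ runs over the cusp forms on $\GL(n+n')$ of a suitable prime conductor, almost all low zeros of $L(s,\pi\times\tau)L(s,\tilde\pi'\times\tau)$ are simple, lie on the critical line, and are locally in arithmetic progression. We assume no self-duality, Ramanujan bound or functoriality. This extends a phenomenon of Deuring, Montgomery--Weinberger and Conrey--Iwaniec from quadratic characters to all ranks. As an application, a weak form of the random matrix conjectures implies a zero-free region of width $(\log C(\chi))^{-A}$ for the twists $L(s,\pi\times(\pi'\otimes\chi))$.
\end{abstract}

\maketitle

\section{Introduction and the main result}

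The method of de la Vall\'ee Poussin leaves open the possibility that a quadratic Dirichlet $L$-function has a zero very close to $s=1$. For a long time there were two main ways to study such a zero. Siegel \cite{Siegel} compared it with a zero of another $L$-function and obtained the ineffective bound $L(1,\chi)\gg_\epsilon C(\chi)^{-\epsilon}$. Deuring \cite{Deuring} and Montgomery--Weinberger \cite{MW} found that it would make the zeros of other $L$-functions abnormally regular. Along the second path, Conrey and Iwaniec \cite{CI} proved for imaginary quadratic fields that $L(1,\chi)$ exceeds a negative power of $\log C(\chi)$, provided that enough gaps between zeros of $\zeta(s)$ are below half the average. (Exceptional zeros of Dirichlet $L$-functions have recently been excluded by other means \cite{OpenAI}. We do not use this.)

Let $\FF_n$ be the set of cuspidal automorphic representations of $\GL_n(\A_\Q)$ with unitary central character. For $\pi\in\FF_n$, write $\tilde\pi$ for the contragredient, $C(\pi)\geq3$ for the analytic conductor, and $r_\pi$ for the residue of $L(s,\pi\times\tilde\pi)$ at $s=1$. Brumley \cite{Brumley} bounded $|L(1,\pi\times\pi')|$ and $r_\pi$ from below by negative powers of the conductors. Harcos and Thorner \cite{HT} carried over Siegel's method, proving that
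\begin{equation}\label{eq:HT}
|L(1,\pi\times(\pi'\otimes\chi))|\gg_{\pi,\pi',\epsilon}C(\chi)^{-\epsilon},\qquad\chi\in\FF_1.
\end{equation}
Thorner \cite{Thorner} then proved that $|L(1,\pi\times\pi')|\gg_{\pi,n',\epsilon}C(\pi')^{-\epsilon}$ for all $\pi'\in\FF_{n'}$. The usual route to stronger bounds, or to bounds of this quality with both factors varying, is that of Hoffstein and Ramakrishnan \cite{HR}. It requires the automorphy of tensor products.

In this paper we carry over the second method. The arguments of \cite{CI} need a family over which a product of $L$-functions has a computable mean square, and $\GL_1$-twists do not provide one in high degree. We twist by cusp forms of high rank instead.

Given $(\pi,\pi')\in\FF_n\times\FF_{n'}$, we consider two cases.
\begin{itemize}
\item[(a)] $L(s,\pi\times\pi')$ is entire. We put $N=n+n'$, $\Pi=\pi\boxplus\tilde\pi'$ and $\sL=|L(1,\pi\times\pi')|$.
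\item[(b)] $\pi'=\tilde\pi$ and $n\geq2$. We put $N=n$, $\Pi=\pi$ and $\sL=r_\pi$.
\end{itemize}
Case (a) includes the values at $1+it$, since $\pi'$ may be twisted by $|\cdot|^{it}$. In both cases, let
\begin{equation}\label{eq:V}
C=10C(\pi)C(\pi'),\qquad V=(\log C)\max_{\pi_0\in\{\pi,\pi'\}}L\Big(1+\frac1{\log C},\pi_0\times\tilde\pi_0\Big).
\end{equation}
We always have $4\leq V\ll_\epsilon C^\epsilon$, by Li's bound \cite{Li} (see \cite[Lemma~3.2]{HT}). We have $V\ll(\log C)^{O(1)}$ if $\pi$ and $\pi'$ satisfy the Ramanujan conjecture, and $V\ll(\log C)^2$ if they are $\GL_1$-twists of fixed representations.

Fix $T\geq T_0(N)$, where $T_0(N)$ is sufficiently large. For a large prime $q$, let $\mathcal F(q)$ be the set of $\tau\in\FF_N$ of conductor $q$ whose central character is trivial on $\R_{>0}$ and for which $\tau_\infty$ is spherical with Langlands parameters of modulus at most $T$. We write $\E$ for the average over $\mathcal F(q)$ with weights proportional to $1/r_\tau$. On the critical line, the expected mean spacing of the low zeros of $L(s,\Pi\times\tau)$ is
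\[
h=\frac{2\pi}{N\log q}.
\]
Throughout, zeros are nontrivial and are counted with multiplicity. Let $0<\eta<1/4$ and $J=\lfloor1/\eta\rfloor$. We call a zero $\rho$ of $L(s,\Pi\times\tau)$ \emph{$\eta$-regular} if the disc $|s-\rho|\leq(J+\frac12)h$ contains exactly $2J+1$ zeros $\rho_{-J},\dots,\rho_J$, and these satisfy
\[
\Re\rho_j=\tfrac12,\qquad|\rho_j-\rho-ijh|\leq\eta h.
\]
In particular, an $\eta$-regular zero is simple and lies on the critical line.

\begin{theorem}\label{thm:main}
There exists $A=A(N,T,\eta)>0$ with the following property. In either case \textup{(a)} or case \textup{(b)}, if $q$ is a prime with
\begin{equation}\label{eq:range}
V^A\leq\log q\leq\sL^{-1/8},
\end{equation}
then
\[
\E\,\#\{\rho\colon L(\rho,\Pi\times\tau)=0,\ |\Im\rho|\leq T,\ \rho\text{ is not $\eta$-regular}\}\leq\eta\log q.
\]
\end{theorem}

\begin{remark}
There are $\asymp\log q$ zeros with $|\Im\rho|\leq T$, so all but a proportion $O(\eta)$ of them are regular. A real zero $\beta$ of $L(s,\pi\times\pi')$ gives $\sL\ll(1-\beta)V^2$ by Lemma~\ref{lem:V}. Thus \eqref{eq:range} contains primes as soon as $1-\beta$ is below a large negative power of $V$.
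\end{remark}

\begin{remark}
The principal goal in this subject is to eliminate the exceptional zero, and we do not achieve it. Theorem~\ref{thm:main} is unconditional, but it does not by itself widen any zero-free region. It reduces that problem to a question on the spacing of zeros, which in case (a) does not involve $\pi'$. We also work only over $\Q$.
\end{remark}

Section~\ref{sec:app} states two applications and Section~\ref{sec:prelim} collects our tools. Section~\ref{sec:strategy} states the key mean value estimate, which is proved in Section~\ref{sec:key}. The theorems are deduced in Sections~\ref{sec:main} and~\ref{sec:last}.

\section{Two applications}\label{sec:app}

\subsection{Zero-free regions from the spacing of zeros}
Fix $\pi\in\FF_n$ and $N>n$. The low zeros of $L(s,\pi\times\tau)$ have expected mean spacing $2\pi/(n\log q)$.

\begin{hypothesis}
There exist $T\geq T_0(N)$, $c>0$ and a compact set $I\subset(0,\infty)$ disjoint from $\frac nN\Z$ such that the following holds for all large primes $q$. On average over $\tau\in\mathcal F(q)$, at least $c\log q$ zeros $\rho$ of $L(s,\pi\times\tau)$ with $|\Im\rho|\leq T$ admit another zero $\rho'$ with $\frac{n\log q}{2\pi}|\rho-\rho'|\in I$.
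\end{hypothesis}

The random matrix conjectures \cite{KS} predict this for every interval $I$ of positive length.

\begin{theorem}\label{thm:ZFR}
Assume Hypothesis $\mathrm S(\pi,N)$. There exists $B>0$ such that for every $\pi'\in\FF_{N-n}$ for which $L(s,\pi\times\pi')$ is entire, we have
\begin{equation}\label{eq:ZFR}
|L(\sigma,\pi\times\pi')|\geq V^{-B},\qquad1-V^{-B}\leq\sigma\leq1.
\end{equation}
\end{theorem}

For the entire twists in \eqref{eq:HT}, this replaces $C(\chi)^{-\epsilon}$ by $(\log C(\chi))^{-2B}$. In particular, it gives a zero-free region of width $\gg(\log(|t|+3))^{-2B}$ in the $t$-aspect. When $\pi$ is trivial, the hypothesis concerns only standard $L$-functions on $\GL_N$, and the conclusion covers every entire standard $L$-function on $\GL_{N-1}$. For $N=2$ the forbidden lattice is $\frac12\Z$, as in \cite{CI}.

\subsection{An unconditional dichotomy}

\begin{theorem}\label{thm:dich}
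Fix $\pi\in\FF_n$, $N>n$ and $T\geq T_0(N)$. Either the conclusion of Theorem~\ref{thm:ZFR} holds, or there is an infinite sequence of primes $q$ along which, on average over $\tau\in\mathcal F(q)$, a proportion $1-o(1)$ of the zeros of $L(s,\pi\times\tau)$ with $|\Im\rho|\leq T$ are simple and lie on the critical line.
\end{theorem}

\section{Properties of $L$-functions and automorphic forms}\label{sec:prelim}

Implied constants may depend on $N$ and $T$. The letter $c$ in an exponent denotes a constant that depends only on $N$ and may change from line to line. We write $\pi_1=\pi$ and $\pi_2=\tilde\pi'$, and we let $M\leq C$ be the arithmetic conductor of $\Pi$.

\subsection{Rankin--Selberg $L$-functions}
We use the following facts, for which see \cite[Section~3]{HT}. Rankin--Selberg $L$-functions have the usual functional equation, Hadamard product and convexity bound. Their parameters at $p$ have modulus at most $p^\theta$, and their archimedean parameters have real part at least $-\theta$, where $\theta<1$ depends only on the ranks. The Dirichlet coefficients of $L(s,\pi\times\tilde\pi)$ and of its logarithm are nonnegative. Finally,
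\begin{equation}\label{eq:CS}
|\lambda_{\pi\times\pi'}(m)|^2\leq\lambda_{\pi\times\tilde\pi}(m)\lambda_{\pi'\times\tilde\pi'}(m),
\end{equation}
and the same inequality holds for the coefficients of the logarithms.

Let $\mathbf m=(\nu_p)_p$ run over families of partitions with at most $N$ parts, almost all empty. Put $|\mathbf m|=\prod_pp^{|\nu_p|}$. Let $s_{\mathbf m}(\Pi)$ be the product over $p$ of the Schur polynomials $s_{\nu_p}$ evaluated at the parameters of $L(s,\Pi_p)$, and let $\lambda^\natural(m)=\sum_{|\mathbf m|=m}|s_{\mathbf m}(\Pi)|^2$. If $\tau\in\mathcal F(q)$ and $q\nmid M$, then $L(s,\Pi\times\tau)$ is entire of conductor $(Mq)^N$, and Cauchy's identity gives
\begin{equation}\label{eq:Cauchy}
\lambda_{\Pi\times\tau}(m)=\sum_{|\mathbf m|=m}s_{\mathbf m}(\Pi)s_{\mathbf m}(\tau).
\end{equation}

\begin{lemma}\label{lem:V}
Let $\mathcal L(s)$ be $L(s,\pi\times\pi')$ in case \textup{(a)} and $(s-1)L(s,\pi\times\tilde\pi)$ in case \textup{(b)}.
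\begin{enumerate}
\item We have $r_{\pi_i}\ll V$. If $|\Re s-1|\leq1/(2\log C)$ and $|\Im s|\leq1$, then $\mathcal L(s)\ll V$ and $\mathcal L'(s)\ll V^2$.
\item For all $x>0$, we have $\sum_{x<m\leq2x}\lambda_{\pi_i\times\tilde\pi_i}(m)/m\ll V$.
\item The products over $p\mid M$ of $L_p(1,\pi_i\times\tilde\pi_i)$, of $|L_p(1+it,\pi\times\pi')|^{\pm1}$ and of $\sum_j\lambda^\natural(p^j)p^{-j}$ are $\ll V^c$. Moreover, $\sum_m\lambda^\natural(m)m^{-1-1/\log C}\leq V^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:CS}, the $L$-functions in question are at most $V$ on $\Re s=1+1/\log C$. They are $\ll(C(|t|+1))^c$ on $\Re s=1/2$. The Phragm\'en--Lindel\"of principle and Cauchy's formula give (1).

For $x\leq C^c$, (2) follows from \eqref{eq:V}. For larger $x$, we majorize the sum smoothly and move the contour to $\Re s=1/2$, obtaining $O(r_{\pi_i}+1)$.

Moving from $s=1$ to $s=1+1/\log C$ changes $\log L_p(s,\pi_i\times\tilde\pi_i)$ by $O(\log p/\log C)$. This proves the first bound in (3), and the logarithmic form of \eqref{eq:CS} gives the second. The same inequality with one factor trivial, combined with Cauchy's identity, shows that $\sum_j\lambda^\natural(p^j)p^{-js}\leq\prod_iL_p(s,\pi_i\times\tilde\pi_i)^2$ for $s\geq1$. The last two bounds follow.
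\end{proof}

\subsection{Whittaker functions}
Let $\sN\subset\sP\subset\GL_N$ be the upper unipotent group and the stabilizer of the row vector $e_N$. Let $\psi$ be the standard generic character of $\sN$, and let $K_1(M)=\{k\in\GL_N(\hat\Z):e_Nk\equiv e_N\bmod M\}$. At every place, the Whittaker model of a generic irreducible unitary representation has the invariant norm $\|W\|^2=\int_{\sN\backslash\sP}|W|^2$. We need two further results.

First, at a finite place the normalized newform satisfies $W(p^\nu)=\delta^{1/2}(p^\nu)s_\nu$ for dominant $\nu$ with $\nu_N=0$, and it vanishes at nondominant $\nu$ \cite{Miyauchi}. Here $\delta$ is the modulus character.

Second, let $f$ be a cusp form in $\pi$, or a vector in the representation unitarily induced from $\pi_1\otimes\pi_2$ in case (a). Suppose that the Whittaker function of $f$, or of its Eisenstein series, is $W_S\otimes W^S$, where $S\ni\infty$ is finite and $W^S$ is the normalized spherical vector. Then, respectively \cite[\S8.1]{BPCZ},
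\begin{equation}\label{eq:norm}
\|f\|^2=\gamma_S\,r_\pi^S\|W_S\|^2,\qquad\|f\|^2=\gamma_S\,r_{\pi_1}^Sr_{\pi_2}^S|L^S(1,\pi_1\times\tilde\pi_2)|^2\|W_S\|^2.
\end{equation}
The superscript removes the Euler factors in $S$, and $\gamma_S$ is a measure constant with $\gamma_S^{\pm1}\ll\prod_{p\in S}(1+1/p)^c$.

For $\tau\in\mathcal F(q)$, let $\phi_\tau$ be the cusp form whose $\bar\psi$-Whittaker function is the normalized newform at the finite places and a spherical unit vector $W_\tau$ at infinity. Then $\|\phi_\tau\|^2\asymp r_\tau$. The $W_\tau$ lie in a fixed compact set of nonzero functions. Hence we can fix a finite set $\mathcal W$ of smooth functions $w_0$ on $\GL_N(\R)/\R_{>0}$, transforming by $\psi$ and compactly supported modulo $\sN(\R)$, such that
\begin{equation}\label{eq:w0}
\sum_{w_0\in\mathcal W}|(w_0,W_\tau)|^2\asymp1,\qquad(w_0,W_\tau)=\int_{\sN(\R)\backslash\GL_N(\R)/\R_{>0}}w_0W_\tau.
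\end{equation}

The next lemma is a uniform version of the theory of the Kirillov model in \cite{Jacquet}. Below, $D$ denotes an element of the enveloping algebra $U(\mathfrak{gl}_N)$.

\begin{lemma}\label{lem:Xi}
Let $w$ be a smooth function on $\GL_N(\R)$ that transforms by $\psi$ and is compactly supported modulo $\sN(\R)$. There is a smooth map $\Xi$ from $\R^N$ to the Whittaker model of $\Pi_\infty$, supported in $e_N\operatorname{supp}(w)$, such that
\[
\Xi(e_Ng)(g)=w(g),\qquad\|D\partial^j\Xi(x)\|\ll_{D,j,w}C^{N(\deg D+|j|)}.
\]
The dependence on $w$ is through its support and finitely many derivatives.
\end{lemma}

\begin{proof}
By \cite[Proposition~5]{Jacquet}, for each $g$ there is a unique $W_g$ in the Whittaker model with $W_g(p)=w(pg)$ for all $p\in\sP(\R)$. Put $\Xi(e_Ng)=\Pi_\infty(g)^{-1}W_g$. This depends only on $e_Ng$. It suffices to show that for $p$ in a compact subset of $\sP(\R)$, the value $DW(p)$ is $O(C^{N\deg D})$ times a sum of absolute values of derivatives of $W|_{\sP}$ at $p$. After translating, we may take $p=1$.

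Consider the quotient of $U(\mathfrak{gl}_N)$ by the right ideal generated by the $Z-d\psi(Z)$ with $Z\in\operatorname{Lie}\sN$. Filter it by giving the matrix unit $E_{ij}$ degree $i-j+1$. The associated graded is the ring of polynomials on Hessenberg matrices with fixed nonzero off-diagonal. It is generated by the $E_{ij}$ with $j\leq i<N$ and the coefficients of the characteristic polynomial. Thus $D$ is congruent to $\sum_iz_iD_i$, where $D_i\in U(\operatorname{Lie}\sP)$ and $z_i$ is central of degree at most $N\deg D$. Each $z_i$ acts on $\Pi_\infty$ by a scalar of size $O(C^{N\deg D})$.
\end{proof}

\subsection{Lattices}
Let $X$ be the space of unimodular lattices in $\R^N$, with its invariant probability measure. A function on $\GL_N(\Q)\backslash\GL_N(\A)^1/K_1(M)$ is a function $F(\Lambda,\alpha)$ of $\Lambda\in X$ and a class $\alpha\in\Lambda/M\Lambda$ of order $M$. We extend it by zero to the other classes, so that
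\[
\|F\|^2\asymp M^{-N}\int_X\sum_\alpha|F(\Lambda,\alpha)|^2\,d\Lambda.
\]
Similarly, a function of principal level $M$ is a function of a lattice with a basis modulo $M$. Integrals of such functions include an average over the basis.

Let $b_1\leq\dots\leq b_N$ be the exponentials of the slopes of the canonical polygon of $\Lambda$ \cite{Grayson}. They have product $1$ and are comparable to the successive minima \cite{Borek}. If $b_k<b_{k+1}$, the canonical filtration contains a sublattice $\Lambda_1$ of rank $k$. It is characterized by the condition that all its slopes are less than all slopes of $\Lambda_2=\Lambda/\Lambda_1$, and the slopes of $\Lambda$ are those of $\Lambda_1$ and $\Lambda_2$ together.

Let $U_k$ be the group of linear maps that act trivially on $\R\Lambda_1$ and on $\R^N/\R\Lambda_1$. It preserves $\Lambda_1$, $\Lambda_2$ and hence the $b_i$. The $U_k$-orbit of $(\Lambda,\alpha)$ is a torus. The average $F_k$ of $F$ over this torus is a constant term of $F$.

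\begin{lemma}\label{lem:decay}
Suppose that $\|DF\|\ll_DC^{N\deg D}\cN$ for all $D$. If $b_k<b_{k+1}$, then for every $j\geq1$,
\[
(F-F_k)(\Lambda,\alpha)\ll_jC^{cj}b_1^{-c}(b_k/b_{k+1})^j\cN.
\]
\end{lemma}

\begin{proof}
The injectivity radius at $\Lambda$ is $\gg b_1^c$. By Sobolev's inequality, the derivatives of $F$ of order $j$ are $\ll_jC^{cj}b_1^{-c}\cN$ on the whole orbit. On the orbit, $F$ is periodic under $M\operatorname{Hom}(\Lambda_2,\Lambda_1)$, a lattice with a basis of vectors of length $\ll Mb_k/b_{k+1}$. It remains to note that a function on $\R^d/\Z^d$ differs from its mean by $O_j(1)$ times the supremum of its derivatives of order $j$.
\end{proof}

\begin{lemma}\label{lem:RS}
Let $\pi_0\in\FF_k$ be one of the $\pi_i$ or $\tilde\pi_i$. For $\alpha\in(\Z/M\Z)^k$ and $x\in\R^k$, let $f(\cdot;\alpha;x)$ be a cusp form in $\pi_0$ of principal level $M$, depending measurably on $x$. For every $R_0>0$,
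\[
\int_{R_0}^{2R_0}\int\sum_{0\neq v\in\Lambda}|f(\Lambda;v;v/R)|^2\,d\Lambda\,\frac{dR}{R^{k+1}}
\ll\frac{V^c}{r_{\pi_0}}M^{-k}\sum_\alpha\int_{\R^k}\|f(\cdot;\alpha;x)\|^2\,dx,
\]
where $\Lambda$ runs over unimodular lattices of rank $k$ with a basis modulo $M$.
\end{lemma}

\begin{proof}
Let $S$ consist of $\infty$ and the primes dividing $M$. Regard $f$ as a $\pi_0$-valued function on $\R^k\times\hat\Z^k\subset\A^k$, with Whittaker function $W(g;x)$. The vector $e_kg$ is constant on cosets of $\sP(\A)$. Thus Rankin--Selberg unfolding turns the left side into a constant times
\[
\int_{\sN(\A)\backslash\GL_k(\A),\ (2R_0)^{-k}\leq|\det g|\leq R_0^{-k}}|W(g;e_kg)|^2|\det g|\,dg.
\]
For fixed $g_S$, the integral over the other places is a sum of $\lambda_{\pi_0\times\tilde\pi_0}(m)/m$ over integers coprime to $M$ in $O(1)$ dyadic intervals. It is $O(V)$ by Lemma~\ref{lem:V}. By the invariance of the local norms, the remaining integral over $g_S$ equals $\int_{\Q_S^k}\|W_S(\cdot;x)\|^2dx$, up to a measure constant that is $\ll V^c$. Now apply \eqref{eq:norm} and Lemma~\ref{lem:V}(3).
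\end{proof}

\subsection{The family}
We need only a short large sieve inequality; compare \cite{BlomerDensity} for stronger ones. The lower bound below uses the method of Lindenstrauss and Venkatesh \cite{LV}.

\begin{lemma}\label{lem:LS}
For large primes $q$, we have $\sum_{\tau\in\mathcal F(q)}r_\tau^{-1}\asymp q^N$. If $q\nmid M$ and $x_m\in\mathbb C$, then
\[
\E\Big|\sum_{m\leq q^{1/3}}x_m\lambda_{\Pi\times\tau}(m)\Big|^2\ll\sum_{m\leq q^{1/3}}|x_m|^2\lambda^\natural(m).
\]
\end{lemma}

\begin{proof}
For $|\mathbf m|\leq q^{1/3}$, let $t_{\mathbf m}=(p^{\nu_p})_p$. Let $w_{\mathbf m}$ be the right $K_1(q)$-invariant function on $\GL_N(\A_f)$ that transforms by $\psi$, is supported on $\sN(\A_f)t_{\mathbf m}K_1(q)$, and equals $\delta^{1/2}(t_{\mathbf m})$ at $t_{\mathbf m}$. For $w_0\in\mathcal W$, put
\[
w=w_0\otimes\sum_{\mathbf m}y_{\mathbf m}w_{\mathbf m},\qquad\mathcal P_w(g)=\sum_{\gamma\in\sN(\Q)\backslash\GL_N(\Q)}w(\gamma g).
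\]
When $\|\mathcal P_w\|^2$ is unfolded, a contributing $\gamma$ has $e_N\gamma\equiv e_N\pmod q$, and $e_N\gamma$ has size and denominator $O(q^{1/3})$. Hence $\gamma\in\sP(\Q)$. Parseval's identity, applied along the successive columns of $\sN$, now gives
\begin{equation}\label{eq:Poincare}
\|\mathcal P_w\|^2\asymp\|w\|^2\asymp q^{-N}\sum|y_{\mathbf m}|^2.
\end{equation}
Also $|\int\mathcal P_w\phi_\tau|\asymp q^{-N}|(w_0,W_\tau)\sum y_{\mathbf m}s_{\mathbf m}(\tau)|$. By Bessel's inequality and \eqref{eq:w0},
\[
\sum_\tau r_\tau^{-1}\Big|\sum y_{\mathbf m}s_{\mathbf m}(\tau)\Big|^2\ll q^N\sum|y_{\mathbf m}|^2.
\]
In view of \eqref{eq:Cauchy}, only the bound $\sum r_\tau^{-1}\gg q^N$ remains.

Consider a representation in the spherical $L^2$-spectrum of level $K_1(q)$, with parameters $\mu_i$ at infinity and $\alpha_j$ at $2$. Unless it is cuspidal of conductor $q$, its cuspidal support has an everywhere unramified member, whose central character is a power of $|\cdot|$. The symmetric function
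\[
\prod_{|I_1|=|I_2|\geq1}\Big(1-2^{\sum_{i\in I_1}\mu_i}\prod_{j\in I_2}\alpha_j\Big),\qquad I_1,I_2\subset\{1,\dots,N\},
\]
therefore vanishes at it. This function is not identically zero. Its product with a nonzero symmetric Paley--Wiener function of $\mu$ is the transform of a compactly supported spherical convolution operator at $\{2,\infty\}$. Apply this operator to $w_0\otimes w_{\emptyset}$, with a fixed spherical $w_0$ chosen so that the result $w$ is nonzero.

Then $\mathcal P_w$ is a combination of cuspidal newforms of conductor $q$. The argument for \eqref{eq:Poincare} shows that $\|\mathcal P_w\|^2\asymp q^{-N}$ and that the Laplacian of $\mathcal P_w$ has squared norm $O(q^{-N})$. If $T_0(N)$ is large, half of the mass of $\mathcal P_w$ thus comes from $\mathcal F(q)$. Each $\tau$ carries mass $\ll q^{-2N}/r_\tau$, and the bound follows.
\end{proof}

\section{Overall strategy}\label{sec:strategy}

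The source of Theorem~\ref{thm:main} is a mean value estimate whose right side is proportional to $\sL$.

\begin{proposition}\label{prop:key}
There is a constant $c_1=c_1(N)$ with the following property. Let $q\nmid M$ be a large prime with $\sL\leq(\log q)^{-8}$. Let $\Phi$ be smooth and supported in $[1,2]$, with its derivatives of order at most $c_1$ bounded by $1$. If $C^{c_1}\leq x_0\leq q^{2N/3}$, then
\[
\int_{x_0}^{2x_0}\E\Big|\sum_m\lambda_{\Pi\times\tau}(m)\Phi(m/x)\Big|^2\frac{dx}{x^2}\ll V^c\sL.
\]
\end{proposition}

The approximate functional equation for $L(s,\Pi\times\tau)$ has about $q^{N/2}$ terms. By Proposition~\ref{prop:key}, for most $\tau$ only the first $C^{c_1}$ matter. Their sum varies much more slowly than the factor $q^{-iNt}$ in the functional equation. So $L(\frac12+it,\Pi\times\tau)$ is locally a multiple of a cosine, and the zeros of that cosine account for almost all zeros.

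To prove the proposition, we express the sum over $m$ as the inner product of $\phi_\tau$ with a theta series built from $\Pi$, and we apply Bessel's inequality. For cuspidal $\Pi$ this approach to second moments is that of \cite{BlomerPeriod,Jana}. The factor $\sL$ comes from \eqref{eq:norm}, as in the proofs of nonvanishing by Eisenstein series \cite{GL,Sarnak}. In case (a) the theta series is not square-integrable. We subtract its constant terms on the pieces of the canonical partition of $X$ and estimate the remainder by Lemma~\ref{lem:RS}. It is essential that this loses no power of $C$.

\section{Establishing the key proposition}\label{sec:key}

\subsection{The test form}
Fix $w_0\in\mathcal W$ and put $w(g)=w_0(g)\Phi(|\det g|)$. In case (b), for $x\in\R^N$, let $F(\cdot;x)$ be the cusp form in $\Pi$ whose Whittaker function is the vector $\Xi(x)$ of Lemma~\ref{lem:Xi} at infinity and the normalized newform at the finite places.

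In case (a), for $|z|\leq1$, let
\[
\Pi_z=\pi_1|\cdot|^{izn'/N}\boxplus\pi_2|\cdot|^{-izn/N}.
\]
Its central character is independent of $z$. The same Whittaker data for $\Pi_z$ define an Eisenstein series $E(f_{z,x})$. Fix $g_0$ with $g_0(z)\ll e^{-\sqrt{|z|}}$ and $\int g_0(z)e^{-izu}dz=1$ for $|u|\leq1$. Put
\[
g_1(z)=\sL^{-1}g_0(z/\sL),\qquad F(\cdot;x)=\int_{-1}^1g_1(z)E(f_{z,x})\,dz.
\]
By Lemma~\ref{lem:V}(1), we have $\int_{-1}^1|g_1(z)L(1+iz,\pi\times\pi')|^2dz\ll V^4\sL$.

Define $\cN^2=V^cr_{\pi_1}r_{\pi_2}\sL$ in case (a) and $\cN^2=V^c\sL$ in case (b). By \eqref{eq:norm}, Lemmas~\ref{lem:V} and~\ref{lem:Xi}, and the Plancherel formula for Eisenstein series \cite{MoW},
\begin{equation}\label{eq:Sob}
\|D\partial_x^jF(\cdot;x)\|\ll_{D,j}C^{N(\deg D+|j|)}\cN.
\end{equation}
We use this only for orders bounded in terms of $N$. Note that $F(\cdot;x)=0$ unless $|x|\asymp1$.

All constant terms of $F$ vanish, except for $F_k$ with $k\in\{n,n'\}$ in case (a). These are integrals of $g_1(z)f_{z,x}$ and of its image under a unitary intertwining operator. By Plancherel's theorem in $z$, they have $L^2$-norm $O(\cN)$ on the space of all pairs $(\Lambda,\Lambda_1)$ with $\Lambda_1$ primitive of rank $k$.

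\subsection{Unfolding}
For $x_0\leq R^N\leq2x_0$ and $\xi\in\Lambda/q\Lambda$, define
\[
\Psi(\Lambda,\xi)=\sum_{v\in\xi}F(\Lambda,v;v/R),\qquad I_\tau(R)=\int_X\sum_\xi\Psi(\Lambda,\xi)\phi_\tau(\Lambda,\xi)\,d\Lambda.
\]
Adelically, $I_\tau(R)$ is a constant times
\[
\frac1{\operatorname{vol}K_1(Mq)}\int_{\sP(\Q)\backslash\GL_N(\A)^1}F(g;e_Ng_\infty/R)\phi_\tau(g)\mathbf1_{e_N+Mq\hat\Z^N}(e_Ng_f)\,dg.
\]
Insert the Whittaker expansion of $\phi_\tau$. At infinity, $\Xi(e_Ng/R)(g)$ equals $w(g/R)$ times the value of the central character at $R$. By the newform formula and \eqref{eq:Cauchy}, the $g_f$ with $|\det g_f|=1/m$ contribute $\lambda_{\Pi_z\times\tau}(m)$, or $\lambda_{\Pi\times\tau}(m)$ in case (b).

In case (a), $\lambda_{\Pi_z\times\tau}(m)$ is a combination of functions $e^{-izu}$ with $|u|\leq\log m\leq1/\sL$, and its coefficients have total size $O(q^c)$. Integrating against $g_1$ gives $\lambda_{\Pi\times\tau}(m)+O(q^ce^{-1/(2\sqrt\sL)})$. Since $\sL\leq(\log q)^{-8}$, in both cases we obtain
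\begin{equation}\label{eq:unfold}
\Big|(w_0,W_\tau)\sum_m\lambda_{\Pi\times\tau}(m)\Phi(m/R^N)\Big|\ll|I_\tau(R)|+\sL.
\end{equation}

We shall construct $\Psi^\circ$ such that $\Psi-\Psi^\circ$ is orthogonal to cusp forms and
\begin{equation}\label{eq:goal}
\int_{x_0\leq R^N\leq2x_0}\int_X\sum_\xi|\Psi^\circ(\Lambda,\xi)|^2\,d\Lambda\,\frac{dR}{R^{N+1}}\ll V^c\sL.
\end{equation}
Bessel's inequality and Lemma~\ref{lem:LS} give $\E|I_\tau(R)|^2\ll\int_X\sum_\xi|\Psi^\circ|^2$. So the proposition will follow from \eqref{eq:w0}, \eqref{eq:unfold} and \eqref{eq:goal}.

\subsection{A partition of $X$}
Let $Y=\max_kb_{k+1}/b_k$, so that $b_1\geq Y^{-N}$. Let $X_0$ be the set where $Y\leq R^{1/(10N)}$. Split its complement into sets $X_k$ according to the least $k$ at which the maximum is attained. In case (a), for $k\in\{n,n'\}$, let $X_k^+\subset X_k$ be the subset where $b_{k+1}\geq1$. Otherwise let $X_k^+$ be empty. Each $X_k^+$ is a union of $U_k$-orbits.

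On $X_k^+$, define $\Psi_k$ as $\Psi$ with $F_k$ in place of $F$, and let $\overline\Psi_k$ be its average over the $U_k$-orbit of $(\Lambda,\xi)$. Put $\Psi^\circ=\Psi-\overline\Psi_k$ on $X_k^+$, and $\Psi^\circ=\Psi$ elsewhere. Cusp forms decay rapidly and have mean zero on each orbit, so they are orthogonal to $\Psi-\Psi^\circ$.

We claim that $F-F_k$ on $X_k^+$, and $F$ on $X_k\setminus X_k^+$, are $O((b_1/R)^N\cN)$. If $c_1$ is large, the factor $C^c$ in Lemma~\ref{lem:decay} is at most $Y^{1/(2N^2)}$. Taking $j$ large there gives the claimed bound for $F-F_k$ on all of $X_k$. This settles the claim unless $F_k\neq0$ and $b_{k+1}<1$. In that event $b_1<1/Y$, so $b_N>Y^{1/N}$, and $b_{k'+1}/b_{k'}>Y^{1/N^2}$ for some $k'>k$. The constant term of $F$ along both $k$ and $k'$ is zero, so $F_k$ is the $U_k$-average of $F-F_{k'}$. Lemma~\ref{lem:decay} with $k'$ completes the proof of the claim.

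There are $O((R/b_1)^N)$ lattice vectors of length $O(R)$. Hence the terms in the claim contribute $O(\cN^2)$ to \eqref{eq:goal}. This is acceptable because $r_{\pi_i}\ll V$.

\subsection{The contribution of $X_0$}
Here $R^{-1/10}\leq b_i\leq R^{1/10}$ for all $i$. Since $R\leq2q^{2/3}$, each class $\xi$ contains $O(1)$ vectors of length $O(R)$. Therefore
\[
\sum_\xi|\Psi(\Lambda,\xi)|^2\ll\sum_{\alpha\in\Lambda/M\Lambda}\sum_{v\in\alpha}|F(\Lambda,\alpha;v/R)|^2.
\]
The nonzero vectors in the dual of $M\Lambda/R$ have length $\gg R^{1/2}$. By Poisson summation, the inner sum is
\[
\ll\Big(\frac RM\Big)^N\int_{\R^N}\Big(|F(\Lambda,\alpha;x)|^2+R^{-1/2}\sum_{|j|\leq N+1}|\partial_x^jF(\Lambda,\alpha;x)|^2\Big)dx.
\]
By \eqref{eq:Sob}, the contribution of $X_0$ to \eqref{eq:goal} is $O(\cN^2)$ when $c_1$ is large. This finishes case (b).

\subsection{The contribution of $X_k^+$}
It remains to bound $\Psi_k-\overline\Psi_k$. Put $k_1=k$ and $k_2=N-k$. After a rotation, over which we integrate at the end, we may identify $\R\Lambda_1$ with $\R^{k_1}$ and its orthogonal complement with $\R^{k_2}$. Write $\Lambda_i=a_i\Lambda_i'$ with $\Lambda_i'$ unimodular, so that $a_1^{k_1}a_2^{k_2}=1$. The vectors of $\Lambda$ are
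\[
(a_1(v_1+uv_2),\,a_2v_2),\qquad v_i\in\Lambda_i',
\]
where $u\in\operatorname{Hom}(\Lambda_2',\R^{k_1})$. We equip each $\Lambda_i'$ with a basis modulo $Mq$. Averaging over $U_k$ means averaging over $u$ modulo $Mq\operatorname{Hom}(\Lambda_2',\Lambda_1')$.

In these coordinates $F_k=F_k(\alpha_1,\alpha_2;x_1,x_2)$ is independent of $u$. As a function of $(\Lambda_1',\Lambda_2')$, it is a cusp form of principal level $M$ in a tensor product of the two $\pi_i$. If $n=n'$, it is a sum of two such terms, which we treat separately. Define
\[
\hat F(\beta,\alpha_2;y,x_2)=M^{-k_1}\sum_{\alpha_1}e\Big(\frac{\langle\beta,\alpha_1\rangle}M\Big)\int_{\R^{k_1}}F_k(\alpha_1,\alpha_2;x_1,x_2)e(-\langle y,x_1\rangle)\,dx_1,
\]
where $e(t)=e^{2\pi it}$, and let
\[
R_1=Mqa_1/R,\qquad R_2=R/a_2.
\]
Write $\xi=(\xi_1,\xi_2)$. For fixed $v_2$, Poisson summation transforms the sum over $v_1\equiv\xi_1\pmod q$ in $\Psi_k$ into
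\[
\Big(\frac R{qa_1}\Big)^{k_1}\sum_{\zeta\in(\Lambda_1')^*}\varepsilon_\zeta\,\hat F\Big(\bar q\zeta,v_2;\frac\zeta{R_1},\frac{v_2}{R_2}\Big)e\Big(\frac{\langle\zeta,uv_2\rangle}{Mq}\Big).
\]
Here $q\bar q\equiv1\pmod M$, and the $\varepsilon_\zeta$ have modulus $1$ and do not depend on $u$.

The terms with $\zeta=0$ or $v_2=0$ are constant in $u$, so they cancel in $\Psi_k-\overline\Psi_k$. Since $b_{k+1}\geq1$ and $R\leq q$, only $O(1)$ vectors $v_2\equiv\xi_2\pmod q$ contribute. For each $v_2\neq0$, distinct $\zeta$ give orthogonal functions of $u$. There are $q^{k_1}$ values of $\xi_1$, and
\[
q^{k_1}(R/qa_1)^{2k_1}=R^NM^{k_1}R_1^{-k_1}R_2^{-k_2}.
\]
Consequently, the mean over $u$ of $R^{-N}\sum_\xi|\Psi_k-\overline\Psi_k|^2$ is
\begin{equation}\label{eq:variance}
\ll\frac{M^{k_1}}{R_1^{k_1}R_2^{k_2}}\sum_{\zeta\neq0}\sum_{v_2\neq0}\Big|\hat F\Big(\bar q\zeta,v_2;\frac\zeta{R_1},\frac{v_2}{R_2}\Big)\Big|^2.
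\end{equation}

By positivity, we may integrate \eqref{eq:variance} over all $\Lambda_1'$, $\Lambda_2'$ and $a_1>0$. We absorb the square root of the modulus character into $F_k$, so that the measure in $a_1$ is $da_1/a_1$. Since $|z|\leq1$, the function $\hat F$ is then a unitary character of $a_1$ times a function of $\log a_1$ with Fourier transform supported in a bounded interval. Writing this function as its own convolution with a fixed Schwartz function, we get, with all other arguments fixed,
\[
|\hat F|^2\big|_{a_1}\ll\int_0^\infty\frac{|\hat F|^2\big|_{a_1=a}}{1+\log^2(a_1/a)}\,\frac{da}a.
\]

Now fix $a$. The map $(\log a_1,\log R)\mapsto(\log R_1,\log R_2)$ is affine with determinant $N/k_2$. Thus the weighted integral over $a_1$ and $R$ is bounded by a sum of integrals over dyadic boxes in $(R_1,R_2)$, with coefficients of total size $O(1)$. On each box, apply Lemma~\ref{lem:RS} first to $(\Lambda_1')^*$ and then to $\Lambda_2'$. We obtain the bound
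\[
\frac{V^c}{r_{\pi_1}r_{\pi_2}}M^{k_1-N}\sum_{\beta,\alpha_2}\int_{\R^N}\|\hat F\|^2
=\frac{V^c}{r_{\pi_1}r_{\pi_2}}M^{-N}\sum_\alpha\int_{\R^N}\|F_k\|^2,
\]
where the norms are taken in $(\Lambda_1',\Lambda_2')$ at $a_1=a$ and the equality is Parseval's identity. Integrating over $a$ and the rotation gives $O(V^c\cN^2/(r_{\pi_1}r_{\pi_2}))$, which is $O(V^c\sL)$. This proves \eqref{eq:goal} and Proposition~\ref{prop:key}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Write $\ell=\log q$, $Q=(Mq)^N$ and $L(s)=L(s,\Pi\times\tau)=\sum\lambda(m)m^{-s}$. The gamma factor is $L_\infty(s)=\prod_{j\leq N^2}\Gamma_\R(s+\mu_j)$, with $\Re\mu_j>-1$ and $\mu_j\ll C$. We first choose large integers $H$ and $K$ in terms of $N$, $T$ and $\eta$, and then we choose $A$. By \eqref{eq:range}, $\ell\geq4^A$ and $\log C\leq V\leq\ell^{1/A}$. The notation $o(1)$ refers to $A\to\infty$.

\subsection{Shortening the approximate functional equation}
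Fix a smooth function $\Omega$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Enlarging $c_1$ if necessary, put
\[
x_1=C^{c_1},\qquad x_2=q^{2N/3},\qquad P(s)=\sum_m\lambda(m)\Omega(m/x_1)m^{-s}.
\]
Call $t$ \emph{admissible} if $|t|\leq H$ and $|t+\Im\mu_j|\geq1/H$ for all $j$. For admissible $t$ and $s=\frac12+it$, let
\[
G(u)=e^{u^2}\frac{L_\infty(s+u)}{L_\infty(s)}\prod_j\Big(1-\frac{u^2}{(s+\mu_j)^2}\Big)\Big(1-\frac{u^2}{(\bar s+\bar\mu_j)^2}\Big).
\]
This is holomorphic for $\Re u\geq-1$. In any fixed vertical strip there, Stirling's formula gives $G(u)\ll_HC^{c|\Re u|}e^{-|\Im u|}$. The functional equation yields
\begin{equation}\label{eq:AFE}
L(s)=S(t)+e^{-2i\vartheta(t)}\overline{S(t)},\qquad S(t)=\sum_m\frac{\lambda(m)}{m^s}Y_t(m),
\end{equation}
where
\[
Y_t(m)=\frac1{2\pi i}\int_{(2)}\Big(\frac{\sqrt Q}m\Big)^uG(u)\frac{du}u,\qquad e^{-2i\vartheta(t)}=\varepsilon Q^{-it}\frac{\overline{L_\infty(s)}}{L_\infty(s)},
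\]
and $\varepsilon$ is the root number. For admissible $t$,
\begin{equation}\label{eq:phase}
\vartheta'(t)=\tfrac12N\ell+O_H(\log C)=(1+o(1))\pi/h.
\end{equation}

Since $C=q^{o(1)}$, shifting contours shows that we may replace $Y_t(m)\Omega(m/x_1)$ by $\Omega(m/x_1)$, and insert the cutoff $\Omega(m/x_2)$, at a total cost of $O_H(q^{-1/2})$. For the remaining terms, we move the contour to $\Re u=1/\ell$ and write
\[
\Omega(m/x_2)-\Omega(m/x_1)=-\int_{x_1}^{x_2}\frac mx\Omega'\Big(\frac mx\Big)\frac{dx}x.
\]
With $\Phi_y(v)=\Omega'(v)v^{1/2-1/\ell-iy}$, we conclude that for all admissible $t$,
\[
S(t)-P(\tfrac12+it)\ll_H\mathcal T:=q^{-1/2}+\ell\int_\R\int_{x_1}^{x_2}\Big|\sum_m\lambda(m)\Phi_y\Big(\frac mx\Big)\Big|\frac{dx}{x^{3/2}}\,e^{-|y|}\,dy.
\]
The derivatives of $\Phi_y$ grow polynomially in $y$. Applying Proposition~\ref{prop:key} on $O(\ell)$ dyadic intervals gives
\begin{equation}\label{eq:T}
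\E\,\mathcal T\ll q^{-1/2}+\ell^2V^c\sL^{1/2}\ll V^c\ell^{-2}.
\end{equation}

\subsection{The short polynomial}
Let
\[
\mathcal M=2+\int_\R\big(|P|^2+|P'|^2+|P''|^2\big)(\tfrac12+it)\,\frac{dt}{1+t^2}.
\]
Lemmas~\ref{lem:LS} and~\ref{lem:V}(3) give $\E\mathcal M\ll V^c$. Call $\tau$ \emph{typical} if $\mathcal M\leq V^K$ and $\mathcal T\leq1/\ell$. By \eqref{eq:T}, the other $\tau$ have total weight $\ll V^{c-K}+V^c/\ell$. Each has $O(\ell)$ zeros with $|\Im\rho|\leq T$. As $V\geq4$, they contribute at most $\eta\ell/2$ to the average in the theorem once $K$ and $A$ are large. From now on, $\tau$ is typical.

We have $|L(3)|\gg1$ and $P(3)=L(3)+O(x_1^{-1/2})$, so $|P(3)|\gg1$. The function $P$ is bounded and holomorphic on $\Re s\geq\frac12$. Poisson's inequality for $\log|P|$ at $s=3$, followed by Jensen's inequality, gives
\[
\int_\R\log^+\frac1{|P(\frac12+it)|}\,\frac{dt}{1+t^2}\ll\log\mathcal M\leq\frac KA\log\ell.
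\]
So the set of $|t|\leq H$ with $|P(\frac12+it)|<\ell^{-1/2}$ has measure $O(H^2K/A)=o(1)$. Also, Sobolev's inequality gives $P'(\frac12+it)\ll HV^{K/2}$ for $|t|\leq H$.

\subsection{Counting zeros}
Divide $[-H,H]$ into blocks of length $Hh$, discarding one incomplete block. Call a block \emph{good} if all its points are admissible and it contains a point $t_0$ with $|P(\frac12+it_0)|\geq\ell^{-1/2}$. The other blocks have total length $O(1/H)$. On a good block,
\[
S(t)=P(\tfrac12+it_0)+O_H(V^{K/2}/\ell)=(1+o(1))P(\tfrac12+it_0).
\]
By \eqref{eq:AFE} and \eqref{eq:phase}, the real-valued function $e^{i\vartheta(t)}L(\frac12+it)$ equals
\[
2|P(\tfrac12+it_0)|\big(\cos(\pi(t-t_0)/h+\varphi)+o(1)\big)
\]
on the block, for some $\varphi\in\R$. Its sign changes produce at least $H-2$ critical zeros in the block, lying within $o(h)$ of consecutive terms of a progression with difference $h$. We \emph{mark} one zero for each such term.

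The Hadamard product gives
\[
\sum_\rho\Re\frac1{3-\rho}=\tfrac12N\ell+O(\log C)=(1+o(1))\frac\pi h.
\]
Since $\int_\R\Re(\frac52-it)^{-1}dt=\pi$, the marked zeros alone contribute at least $(\pi-O(1/H))/h$. Every term is positive, and those with $|\Im\rho|\leq T+1$ are $\gg1$. Hence only $O(\ell/H)$ zeros with $|\Im\rho|\leq T+1$ are unmarked.

A marked zero is $\eta$-regular unless it lies within $(J+3)h$ of an end of its block or of an unmarked zero. Each end and each unmarked zero affects $O(J)$ marked zeros. Thus $O(J\ell/H)$ zeros with $|\Im\rho|\leq T$ fail to be $\eta$-regular. For large $H$ this is at most $\eta\ell/2$, and Theorem~\ref{thm:main} follows.

\section{Proofs of Theorems~\ref{thm:ZFR} and~\ref{thm:dich}}\label{sec:last}

In case (a), every zero of $L(s,\pi\times\tau)$ is a zero of $L(s,\Pi\times\tau)$. By Lemma~\ref{lem:V}(1) and the bound $V\geq4$, the conclusion \eqref{eq:ZFR} follows, for a suitable $B$, from any bound $\sL\gg V^{-B'}$ that is uniform in $\pi'$.

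\begin{proof}[Proof of Theorem~\ref{thm:ZFR}]
Let $T$, $c$ and $I$ be as in Hypothesis $\mathrm S(\pi,N)$, and suppose that it applies for $q\geq q_0$. Choose $\eta<\min(c,1/4)$ so small that $\frac NnI$ is contained in $(0,J)$ and has distance greater than $\eta$ from $\Z$. If $\rho$ and $\rho'$ are as in the hypothesis, then $|\rho-\rho'|/h\in\frac NnI$, so $\rho$ is not $\eta$-regular. By Theorem~\ref{thm:main}, no prime $q\geq q_0$ can satisfy \eqref{eq:range}. Bertrand's postulate now gives $\sL^{-1/8}\leq2\max(V^A,\log q_0)$, that is, $\sL\gg V^{-8A}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
Suppose that the first alternative fails. Given $\eta$, let $A$ be as in Theorem~\ref{thm:main}; we may assume that $A\geq1/\eta$. There is a $\pi'$ with $\sL\leq V^{-16A}$, so \eqref{eq:range} contains a prime $q$. For this $q$, on average at most $\eta\log q$ zeros of $L(s,\pi\times\tau)$ with $|\Im\rho|\leq T$ are multiple or off the critical line.

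On the other hand, the zeros of $L(s,\pi\times\tau)$ satisfy $\sum_\rho\Re(3-\rho)^{-1}=\frac n2\log q+O_\pi(1)$. For large $q$, those with $|\Im\rho|>T$ contribute $O_N(T^{-1}\log q)$. Since $T\geq T_0(N)$, there are $\gg\log q$ zeros with $|\Im\rho|\leq T$. The theorem follows on letting $\eta\to0$.
\end{proof}

\end{document}
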